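\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\Ql{{\Q_\ell}}
\def\Zl{{\Z_\ell}}
\def\A{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\M{{\mathcal M}}
\def\p{{\mathfrak p}}
\def\G{{\mathsf G}}
\def\e{{\epsilon}}
\def\Xbar{{\overline X}}
\def\Ybar{{\overline Y}}
\def\kbar{{\overline k}}
\def\chibar{{\overline\chi}}
\def\dbar{{\overline\partial}}
\def\Pminus{{\P^1-\{0,1,\infty\}}}

\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Inn{\operatorname{Inn}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\tr{\operatorname{tr}}
\newcommand\GL{\operatorname{GL}}

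\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Unipotent Anabelian Geometry of Affine Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A basic aim of anabelian geometry is to recover a hyperbolic curve $X$ over a
finitely generated field $k$ of characteristic zero from the outer action of
$G_k$ on its geometric fundamental group. This was done by Nakamura \cite{Nak}
in genus $0$, by Tamagawa \cite{Tam} for affine curves, and by Mochizuki
\cite{Moc} in general. Mochizuki needs only the pro-$\ell$ completion, and there
are now versions for solvable quotients of small derived length \cite{Yam,Met}.
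In all of these results one is given a profinite group, and with it a supply of
finite coverings of $X$.

The part of the fundamental group that is motivic in the sense of Deligne
\cite{Del}, and that is used in the Diophantine work of Kim \cite{Kim}, is its
unipotent completion $U_X$ over $\Ql$. This group has no subgroups of finite
index and no given integral structure. Its abelianization determines the
Jacobian only up to isogeny. It is therefore not clear that it should determine
the curve.

In this paper we prove that it does, for every affine hyperbolic curve and every
prime $\ell$. Denote the smooth compactification of $X$ by $\Xbar$. Call an
isomorphism $U_X\to U_Y$ of prounipotent $\Ql$-groups {\em equivariant} if it
respects the outer actions of $G_k$. It is not assumed to respect lattices,
polarizations or inertia groups.

\begin{theorem}
\label{thm:main}
Suppose that $X$ and $Y$ are affine hyperbolic curves over a finitely generated
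field $k$ of characteristic zero and that $\alpha:U_X\to U_Y$ is an equivariant
isomorphism. Then there is an isomorphism $f:X\to Y$ over $k$ such that $\alpha$
induces $\pm f_\ast$ on $H_1(\Xbar,\Ql)$. Moreover, the natural map
$$
\Isom_k(X,Y)\to \Isom_{G_k}(U_X,U_Y)/\Inn U_Y
$$
is a bijection, except possibly when $X$ has genus $\ge 2$ and exactly one cusp.
\end{theorem}

In the last case $X$ and $Y$ are still isomorphic and the map is still
injective. What we leave undecided there is only the sign.

\begin{corollary}
\label{cor:main}
The centralizer of the image of $G_k$ in $\Out U_X$ is finite. Two elliptic
curves $E$ and $E'$ over $k$ are isomorphic if and only if $U_{E-\{0\}}$ and
$U_{E'-\{0\}}$ are equivariantly isomorphic.
\end{corollary}

No hypothesis is made on the size of the Galois image, so curves with complex
multiplication are included.

\medskip

Here is an informal account of the proof. The first problem is to find the
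cusps. The noncommutative Jacobian determinant of an automorphism of $U_X$
defines a cocycle on $G_k$ with values in cyclic words. We compute it by
degenerating $X$ to a union of copies of $\Pminus$. The answer is a sum of
Soul\'e characters, multiplied by the odd power sums of the inertia generators.
These power sums determine the generators.

The second problem is to find the lattice $H_1(\Xbar,\Z)$ inside
$H_1(\Xbar,\Ql)$. Suppose that $X=\Xbar-\{p\}$. The group $U_X$ sees the
Alexander module of $X$ only in a formal neighbourhood of the trivial character.
A flatness argument carries enough of this information to most characters $\chi$
of $\ell$-power order. At such a character the Alexander module is part of a
$1$-motive, so by the Tate conjecture for $1$-motives its real period is
determined by the Galois action. This period is a value of the Green function of
$\Xbar$ twisted by $\chi$. It is continuous on the torus of all unitary
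characters, apart from one pole, at the trivial character. The pole determines
the lattice, and thus the polarized Jacobian. The rest of the Green function
determines the position of the cusps.

In related work, Hain \cite{Hai}, Pulte \cite{Pul} and Kaenders \cite{Kae}
proved Torelli theorems for the mixed Hodge structure on the fundamental group.
There the integral structure is part of the data. Betts \cite{Bet} recovered
local heights from unipotent fundamental groups, and Betts and Dogra \cite{BeDo}
recovered the reduction graph of a curve over a local field from its unipotent
fundamental groupoid. We know of no earlier result that recovers a curve of
positive genus from the Galois action on $U_X$. The specialization of the
Alexander module at characters of finite order goes back to Ihara \cite{Iha}. In
genus $1$ its completion is essentially the elliptic polylogarithm of Beilinson
and Levin \cite{BL}. The Jacobian formula is due to Alekseev, Enriquez and
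Torossian \cite{AET} for $\Pminus$, and our use of pants decompositions
parallels that of Alekseev, Kawazumi, Kuno and Naef \cite{AKKN}.

\medskip

The paper has three parts. In Part~\ref{part:cusps} we recover the inertia
generators. Part~\ref{part:periods} treats twisted Green functions and shows
that they are preserved by equivariant isomorphisms. The curve is reconstructed
in Part~\ref{part:curve}, which ends with two questions.

\section{Notation and Conventions}

Until Section~\ref{sec:fg}, $k$ is a number field and $k\subset\kbar\subset\C$.
Fix an isomorphism $\overline{\Q}_\ell\cong\C$. Denote the $\ell$-adic
cyclotomic character by $\e$. We identify a prounipotent group with its group of
$\Ql$-points. Paths are composed in the order in which they are traversed.

\subsection{Base points and inertia}

Let $X$ be hyperbolic of genus $g$ with $r\ge1$ cusps over $\kbar$. The Lie
algebra $\p=\p_X$ of $U_X$ is free pronilpotent of rank $2g+r-1\ge 2$. The
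centralizer of a non-zero element of $\p$ is the line that it spans, so $U_X$
has trivial center. For a cusp $p$, denote by $x_p\in\p$ the logarithm of a
positively oriented loop about $p$. It is well defined up to conjugacy.

A {\em base point} $b$ is either a $k$-point of $X$ or a non-zero $k$-rational
tangent vector at a cusp. It lifts the outer action to an action $\rho_b$ of
$G_k$ on $U_X$. If $b$ is a tangent vector at $p$, we take $x_p$ to be the
logarithm of the small loop at $b$. Then $\rho_b(\sigma)x_p=\e(\sigma)x_p$.

\subsection{Weights}

The weight filtration of $\p$ satisfies $\p=W_{-1}\p$ and
$\Gr^W_{-1}\p=V:=H_1(\Xbar,\Ql)$. Denote the image of $x_p$ in $\Gr^W_{-2}\p$ by
$\xi_p$. The Lie algebra $\Gr^W\p$ is generated by $V$ and the $\xi_p$, subject
to the one relation
$$
\omega+\textstyle\sum_p\xi_p=0,
$$
where $\omega\in\Lambda^2V$ is dual to the intersection form. The $\xi_p$ are
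non-zero, and no two of them are proportional.

A {\em Frobenius element} of $G_k$ will mean one at a place, not over $\ell$,
where the objects under discussion have good reduction. It acts on $\Gr^W_n\p$
with eigenvalues of weight $n$. So equivariant isomorphisms preserve
$W_\bullet$.

\begin{lemma}
\label{lem:weights}
Any two lifts of a Frobenius element to $\Aut U_X$ are conjugate by an inner
automorphism. An equivariant automorphism of $U_X$ that fixes $V$ and each
$\xi_p$ is inner.
\end{lemma}

\begin{proof}
If $\tau$ is a lift, then $\tau-1$ is invertible on each graded quotient of the
lower central series. So $u\mapsto u\tau(u)^{-1}$ is a bijection of $U_X$, which
gives the first assertion. For the second, we may therefore assume that the
automorphism commutes with $\tau$. It then preserves the splitting of $W_\bullet$
defined by $\tau$. Since it is trivial on $\Gr^W\p$, it is trivial.
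\end{proof}

\part{The Cusps}
\label{part:cusps}

In this part we assume that all cusps are $k$-rational.

\section{The Jacobian Cocycle}

Let $A$ be the completed enveloping algebra of $\p$ and $I$ its augmentation
ideal. Denote by $a\mapsto|a|$ the projection of $A$ onto its quotient $|A|$ by
the closure of $[A,A]$. Set $\cC=|I|/|\p|$. Inner automorphisms act trivially on
$\cC$, so it is a $G_k$-module. Its weights are negative.

A free basis $\gamma_1,\dots,\gamma_n$ of the topological fundamental group
$\pi$ of $X$ gives a basis $\gamma_i-1$ of the left $A$-module $I$. For
$\phi\in\Aut U_X$, write
$$
\phi(\gamma_i)-1=\textstyle\sum_j D_{ij}(\gamma_j-1),\qquad D\in\GL_n(A).
$$
Let $D_0$ be the reduction of $D$ mod $I$ and set
$$
j(\phi)=|\tr\log(DD_0^{-1})|\in\cC.
$$
By the Campbell--Hausdorff formula, the right-hand side defines a homomorphism
$\GL_n(A)\to\cC$. Consequently $j(\phi\psi)=j(\phi)+\phi j(\psi)$, and the use
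of any other $A$-basis of $I$ changes $j$ by a coboundary.

The cocycle $j$ vanishes on $\Aut\pi$, as the matrix of an elementary Nielsen
automorphism is either a permutation matrix or triangular with diagonal entries
in $\pm\pi$. In particular, $j$ does not depend on the choice of the $\gamma_i$.
Since $\pi$ is Zariski dense in $U_X$, it also vanishes on $\Inn U_X$. It
therefore defines a cocycle $j_X:G_k\to\cC$.

\begin{proposition}
\label{prop:jacobian}
There are non-zero $G_\Q$-equivariant homomorphisms
$\kappa_m:G_{\Q(\mu_{\ell^\infty})}\to\Ql(m)$, independent of $X$, such that for
all $\sigma\in G_k$ with $\e(\sigma)=1$,
\begin{equation}
\label{eqn:jacobian}
j_X(\sigma)=\sum_{m\ge3\text{ odd}}\kappa_m(\sigma)\sum_p|x_p^m|.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $X=\Pminus$, with inertia generators $x,y,z$ satisfying
$e^xe^ye^z=1$. The element $\sigma$ acts through the Grothendieck--Teichm\"uller
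group $\mathrm{GT}_1(\Ql)$. By \cite[Thm.~2.5]{AET}, its Jacobian has the form
$|s(-z)-s(x)-s(y)|$ with $s\in t^2\Ql[[t]]$. (The Jacobian of \cite{AET} is,
mod $|\p|$, the one computed in the basis $x,y$ of $I$. Passing to the basis
$e^x-1$, $e^y-1$ does not change it, as $\sigma$ fixes the conjugacy classes of
$x$ and $y$.) When $A$ is made commutative, $\det D$ becomes Ihara's power series
\cite{Iha}. By the theorem of Anderson, Coleman and Ihara--Kaneko--Yukinari
\cite{And,Col,IKY}, its logarithm is
$\sum_{m\ge 3\text{ odd}}\kappa_m(\sigma)(x^m+y^m+z^m)$, where $\kappa_m$ is a
non-zero multiple of the $m$th Soul\'e character. This character is non-zero
\cite{Sou}. So $s(t)=-\sum\kappa_m(\sigma)t^m$, which proves
(\ref{eqn:jacobian}) in this case.

For the general case we use the theorem of Ihara and Nakamura \cite{IN}. It
provides a $\Q$-rational tangential base point of $\M_{g,r}$, at a maximally
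degenerate curve, with the following property. The fundamental groupoid of the
fiber is obtained, compatibly with the action of $G_\Q$, by gluing copies of the
fundamental groupoid of $\Pminus$ at standard tangential base points, according
to a pants decomposition. Denote the resulting action of $\sigma$ by $\sigma_0$.
The outer action of $\sigma$ on $U_X$ is $\phi\sigma_0$, where $\phi$ lies in the
closure of the pure mapping class group. By continuity, $j(\phi)=0$ and $\phi$
fixes each $|x_p^m|$. So it suffices to compute $j(\sigma_0)$.

The definition of $j$ applies to an automorphism, fixing the objects, of the
completion of a finitely generated free groupoid. One takes $D$ to be the matrix
of Fox derivatives with respect to the generating arrows. As before, the result
is unchanged by Nielsen moves. It agrees with the earlier definition: if the
generators are loops at one object and one arrow to each other object, then $D$
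is block triangular and the extra diagonal entries are group-like.

Now assemble the surface from its pairs of pants, gluing one pair of boundary
loops $\gamma,\gamma'$ at a time. Identifying their base points does not change
$D$. Each component of the result still has non-empty boundary, because $r\ge1$.
So one of the two loops belongs to a free basis in which the other is a word in
the remaining generators. Thus $\gamma\gamma'$ belongs to a free basis. It is
fixed by $\sigma_0$, so its row of $D$ is a row of the identity matrix. Imposing
the relation $\gamma\gamma'=1$ deletes this row and the corresponding column,
which does not affect $j$. Therefore $j(\sigma_0)$ is the sum of the
contributions of the pairs of pants. Since $m$ is odd, the two terms that come
from each interior circle cancel.
\end{proof}

\section{Recovering the Inertia Generators}

\begin{theorem}
\label{thm:inertia}
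If $\alpha:U_X\to U_Y$ is an equivariant isomorphism, then there is a unique
bijection $p\mapsto q$ from the cusps of $X$ to those of $Y$ such that
$\alpha(\xi_p)=\xi_q$.
\end{theorem}

\begin{proof}
The curves have the same genus $g$, as $\alpha$ preserves weights. There is a
$w\in\cC_Y$ such that $\alpha j_X(\sigma)-j_Y(\sigma)=\sigma w-w$ for all
$\sigma\in G_k$. Set $G_\infty=\ker\e$. Proposition~\ref{prop:jacobian} gives,
for $\sigma\in G_\infty$,
\begin{equation}
\label{eqn:cobound}
\sigma w-w=\sum_m\kappa_m(\sigma)E_m,\qquad
E_m:=\sum_p|\alpha(x_p)^m|-\sum_q|x_q^m|.
\end{equation}
Let $\tau$ be a Frobenius element. Since $\tau E_m=\e(\tau)^mE_m$ and
$\kappa_m(\tau^{-1}\sigma\tau)=\e(\tau)^{-m}\kappa_m(\sigma)$, the element
$\tau w$ also satisfies (\ref{eqn:cobound}). So $(\tau-1)w$ is
$G_\infty$-invariant. As the weights are negative, $\tau-1$ is bijective on
$\cC_Y$ and on its $G_\infty$-invariants. Hence $w$ is $G_\infty$-invariant. The
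$E_m$ lie in distinct eigenspaces of $\tau$, and $\kappa_m$ is non-zero on
$G_\infty$. It follows that $E_m=0$ for all odd $m\ge3$.

Let $L$ be the span of all but one of the $\xi_q$. Then $T:=\Gr^WA_Y$ is the
tensor algebra on $V\oplus L$, and $\Gr^W_{-2}\p_Y=\Lambda^2V\oplus L$. We claim
that
\begin{equation}
\label{eqn:cyclic}
\Sym^m(\Lambda^2V\oplus L)\to|T|
\end{equation}
is injective when $m>g$. An element $s$ of the source is a combination of words
made of $m$ blocks, each from $V\otimes V$ or from $L$, and is invariant under
permutations of the blocks. If $|s|=0$, then the sum of the cyclic rotations of
$s$ is zero. We may assume that $s$ is homogeneous in $L$.

If $s$ has positive degree in $L$, then a rotation that cuts a block gives words
with an odd number of letters before the first letter from $L$. Such words are
not made of blocks. The other rotations sum to $ms$, so $s=0$. If $s$ has degree
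$0$ in $L$, then rotation by one letter takes $s$ to $-s$. So $s$ is alternating
in each pair of adjacent letters, and thus lies in $\Lambda^{2m}V=0$. This proves
the claim.

The leading term of $E_m$ has weight $-2m$, while $|\p|$ has weights $\ge-2$. So
the injectivity of (\ref{eqn:cyclic}) gives
$\sum_p\alpha(\xi_p)^m=\sum_q\xi_q^m$ in the symmetric algebra for all large odd
$m$. Apply a generic linear functional. Vandermonde's determinant shows that the
two families of vectors agree once pairs of opposite vectors have been removed
from each. There are no such pairs.
\end{proof}

\begin{corollary}
\label{cor:normal}
Suppose that $b$ and $b'$ are tangential base points at corresponding cusps $p$
and $q$. After composing $\alpha$ with an inner automorphism, we have
$$
\alpha(x_p)=x_q\quad\text{and}\quad
\alpha\rho_b(\sigma)\alpha^{-1}=\Ad\big(e^{c(\sigma)x_q}\big)\rho_{b'}(\sigma),
$$
where $c:G_k\to\Ql(1)$ is a continuous cocycle, unramified almost everywhere.
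\end{corollary}

\begin{proof}
Write $\alpha\rho_b(\sigma)\alpha^{-1}=\Ad(u_\sigma)\rho_{b'}(\sigma)$. By
Lemma~\ref{lem:weights}, we can arrange that $u_\tau=1$ for one Frobenius
element $\tau$. Then $\alpha(x_p)-x_q$ lies in $W_{-3}$ and is multiplied by
$\e(\tau)$ under $\rho_{b'}(\tau)$. It is therefore zero. It follows that each
$u_\sigma$ centralizes $x_q$, so that $u_\sigma=e^{c(\sigma)x_q}$. The cocycle
$c$ is unramified wherever $\rho_b$ and $\rho_{b'}$ are.
\end{proof}

In particular, $\alpha$ induces an equivariant isomorphism between the groups of
the curves obtained from $X$ and $Y$ by filling in corresponding cusps.

\part{Periods of Abelian Coverings}
\label{part:periods}

\section{Twisted Green Functions}

Let $C$ be a compact Riemann surface of genus $g\ge1$ and $\widetilde C$ its
universal abelian covering. Set $\T=\Hom(H_1(C,\Z),S^1)$. Fix a point $p\in C$,
a lift $\tilde p$, and a local coordinate $t$ centered at $p$. For $\chi\neq1$
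in $\T$ there is a unique function $\G_\chi=\G_\chi(\,\cdot\,,\tilde p)$ on
$\widetilde C$ such that
\begin{enumerate}
\item $\G_\chi(hy)=\chi(h)\G_\chi(y)$ for all $h\in H_1(C,\Z)$;
\item $\G_\chi$ is harmonic away from the orbit of $\tilde p$, and
$\G_\chi+\log|t|$ is harmonic near $\tilde p$.
\end{enumerate}
If $b$ is a point of $C-\{p\}$, choose a lift $\tilde b$. If $b$ is a non-zero
tangent vector at $p$, let $\tilde b$ be its lift at $\tilde p$, and define
$\G_\chi(\tilde b)$ to be the value of $\G_\chi+\log|t|$ at $\tilde p$, where
$dt(b)=1$. We also denote this last number by $R_\chi(p)$. Changing $b$ changes
it by a constant that does not depend on $\chi$. The Green kernel is hermitian,
so $R_\chi(p)$ is real and equals $R_\chibar(p)$.

\subsection{The pole at the trivial character}

A real harmonic $1$-form $\eta$ defines the character
$\chi_\eta(h)=\exp i\int_h\eta$. Set $\|\eta\|^2=\int_C\eta\wedge\ast\eta$. The
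next lemma uses a standard perturbation argument; cf.\ \cite{PS}.

\begin{lemma}
\label{lem:pole}
The function $\chi\mapsto\G_\chi(\tilde b)$ is continuous on $\T-\{1\}$. As
$\eta\to0$,
$$
\G_{\chi_\eta}(\tilde b)=
\frac{2\pi}{\|\eta\|^2}\exp\Big(i\int_{\tilde p}^{\tilde b}\eta\Big)+O(1),
$$
where the integral is zero when $b$ is a tangent vector.
\end{lemma}

\begin{proof}
Give $C$ a conformal metric of area $1$, and set
$\Delta_\eta=(d+i\eta)^\ast(d+i\eta)$. This is an analytic family of elliptic
operators, invertible when $\chi_\eta\neq1$. We have
$\G_{\chi_\eta}=e^{i\int_{\tilde p}\eta}\,u_\eta$, where $u_\eta$ is the
function on $C$ with $\Delta_\eta u_\eta=2\pi\delta_p$.

Let $s_\eta$ be the product of $-e^{-i\int_p\eta}\log|t|$ with a fixed cutoff
function that equals $1$ near $p$. Then
$f_\eta:=2\pi\delta_p-\Delta_\eta s_\eta$ is smooth and depends smoothly on
$\eta$, and $u_\eta=s_\eta+\Delta_\eta^{-1}f_\eta$. This proves continuity.

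For small $\eta$, the lowest eigenvalue $\lambda_\eta$ of $\Delta_\eta$ is simple
and the others are bounded away from $0$. Since $\eta$ is coclosed,
$\Delta_\eta1=|\eta|^2$. So the normalized eigenfunction is
$\psi_\eta=1+O(\|\eta\|^2)$, and $\lambda_\eta=\|\eta\|^2+O(\|\eta\|^4)$. Also
$$
\langle f_\eta,\psi_\eta\rangle
=2\pi\overline{\psi_\eta(p)}-\lambda_\eta\langle s_\eta,\psi_\eta\rangle
=2\pi+O(\|\eta\|^2).
$$
Therefore $\Delta_\eta^{-1}f_\eta=2\pi\|\eta\|^{-2}+O(1)$ uniformly on $C$.
\end{proof}

\subsection{Locating a point}

\begin{proposition}
\label{prop:robin}
Suppose that $g\ge2$ and that $p,q\in C$. If $R_\chi(p)-R_\chi(q)$ is independent
of $\chi\in\T-\{1\}$, then either $p=q$, or $C$ is hyperelliptic and $p$ and $q$
are exchanged by the hyperelliptic involution.
\end{proposition}

\begin{proof}
Suppose that $p\neq q$. We must show that every holomorphic $1$-form that
vanishes at $p$ vanishes at $q$.

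Let $L_\chi$ be the flat unitary line bundle defined by $\chi$. Let
$\varphi_1,\dots,\varphi_{g-1}$ be an orthonormal basis of
$H^0(C,K\otimes L_\chi)$. In a local coordinate, set
$B_\chi(y,z)=\sum\varphi_i(y)\overline{\varphi_i(z)}$. Its restriction to the
diagonal defines a measure $\beta_\chi$ on $C$. By Stokes' theorem,
$\partial_y\G_\chi(y,z)$ is orthogonal to each $\varphi_i$. Its polar part is
$-1/2(y-z)$. Applying $\dbar_z$ to the orthogonality relation gives the formula
of Bergman and Schiffer \cite{BS}:
$$
\partial_y\dbar_z\G_\chi(y,z)=-\tfrac{\pi}{2}B_\chi(y,z).
$$
The function $\G_\chi(y,z)+\log|y-z|$ is harmonic in each variable, and
$\overline{\G_\chi}=\G_\chibar$. So the Euclidean Laplacian of $R_\chi$ is
$-2\pi(\beta_\chi+\beta_\chibar)$.

Let $w$ be a real harmonic function on $C-\{p,q\}$ with singularities $\log|t|$
at $p$ and $-\log|t|$ at $q$. Apply Green's formula to $w$ and the differences
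$R_\chi-R_{\chi'}$, which are smooth functions on $C$. The hypothesis shows that
there is a constant $c_0$ such that
\begin{equation}
\label{eqn:const}
\int_Cw\,(\beta_\chi+\beta_\chibar)=c_0\qquad\text{for all }\chi\neq1.
\end{equation}

We now rewrite this on the theta divisor $\Theta\subset\Pic^{g-1}C$, much as in
\cite{Fal2}. The Abel map $C^{(g-1)}\to\Theta$ is an isomorphism over the smooth
locus. Define $F(z_1+\dots+z_{g-1})=\sum w(z_i)$. The determinant
$\Omega_\chi=\det(\varphi_i(z_j))$ is a holomorphic $(g-1)$-form on $C^{(g-1)}$
with values in $L_\chi$. Expanding it gives
$$
\int_Cw\,\beta_\chi=\int_\Theta F\,|\Omega_\chi|^2\Big/\int_\Theta|\Omega_\chi|^2.
$$
The divisor $\Theta$ is normal, and $H^1(\Pic^{g-1}C,L_\chi)=0$. So by adjunction
$\Omega_\chi$ is the restriction of a section of $\mathcal O(\Theta)\otimes
L_\chi$. Such a section is a multiple of a translate of the theta function
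$\vartheta$. Denote by $\|\vartheta\|$ the usual norm, whose curvature is
translation invariant. Then
$$
|\Omega_\chi|^2=\text{const}\cdot\|\vartheta\|^2(u-e_\chi)\,d\nu(u),
$$
where $\chi\mapsto e_\chi$ is an isomorphism $\T\to\Pic^0C$, and where $\nu$ is
the measure on $\Theta$ defined by $\|\cdot\|$ and adjunction. This measure is
independent of $\chi$ and positive on the smooth locus. Both $\nu$ and
$\|\vartheta\|$ are invariant under $u\mapsto K-u$. Finitely many non-trivial
translates of $\Theta$ have empty intersection, so $1$ and $F$ are
$\nu$-integrable.

Substitute $K-u$ for $u$ in the integrals for $\chibar$. Equation
(\ref{eqn:const}) becomes
$$
\int_\Theta\|\vartheta\|^2(u-e)\,\big(F(u)+F(K-u)-c_0\big)\,d\nu(u)=0.
$$
This holds for all $e\neq0$ in $\Pic^0C$, and so for all $e$. No Fourier
coefficient of $\|\vartheta\|^2$ vanishes. Indeed, if $Z$ is a period matrix,
unfolding the theta series shows that they are non-zero multiples of the Gaussian
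integrals
$$
\int_{\R^g}\exp\big(\pi i\,(v+m)^tZ(v+m)-\pi i\,v^t\overline Zv
-2\pi i\,n^tv\big)\,dv,\qquad m,n\in\Z^g.
$$
Hence $F(u)+F(K-u)=c_0$ almost everywhere on $\Theta$. That is, the sum of $w$
over the zeros of a holomorphic $1$-form equals $c_0$ for a dense set of forms.
But this sum tends to $-\infty$ near any form that vanishes at $p$ and not at
$q$.
\end{proof}

\section{Real Periods of $1$-Motives}

Suppose that $M=[L\to B]$ is a $1$-motive over $k$. Denote the cocharacter group
of the toric part of $B$ by $P$. The quotient of $B(\C)$ by its maximal compact
subgroup is $P\otimes\R$. We normalize this so that $y(t)\mapsto\log|t|\,y$ for
all $y\in P$. Composing with $L\to B(\C)$ gives a map
$$
\delta_M:L\to P\otimes\R,
$$
which is functorial in $M$. Denote the $\ell$-adic realization of $M$, tensored
with $\overline{\Q}_\ell\cong\C$, by $V(M)$. Then $\Gr^W_0V(M)=L\otimes\C$ and
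$W_{-2}V(M)=P\otimes\C$, where $\Zl(1)$ is trivialized by the $e^{2\pi i/\ell^n}$.

\begin{lemma}
\label{lem:tate}
Every $G_k$-equivariant map $F:V(M)\to V(M')$ satisfies
$\delta_{M'}\circ\Gr^W_0F=F\circ\delta_M$.
\end{lemma}

\begin{proof}
The theorem of Faltings \cite{Fal}, as extended to $1$-motives by Jannsen
\cite{Jan} (see also \cite{Jos}), states that
$\Hom_k(M,M')\otimes\Zl\cong\Hom_{G_k}(T_\ell M,T_\ell M')$. So $F$ is a linear
combination of morphisms of $1$-motives.
\end{proof}

\begin{lemma}
\label{lem:ss}
Let $N$ be the kernel of the action of $G_k$ on the $\ell$-adic Tate module of an
abelian variety. For all $1$-motives $M$ and $M'$, the $G_k$-module
$E=\Hom_N(V(M),V(M'))$ is semi-simple.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the identity component of the Zariski closure of the image
of $G_k$ in $\GL(E)$, and $\mathfrak u$ the Lie algebra of its unipotent radical.
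By Faltings' semi-simplicity theorem, the Lie algebra of $G_k/N$ is reductive. So
$\mathcal G$ centralizes $\mathfrak u$. The same theorem implies that $\Gr^WE$ is
semi-simple, so that $\mathfrak u$ lowers weights. A power of a Frobenius element
thus acts on $\mathfrak u$ both trivially and with negative weights. Hence
$\mathfrak u=0$.
\end{proof}

\section{The Alexander Module}

\subsection{Specialization}
\label{sec:special}

Suppose that $X=\Xbar-\{p\}$ has genus $\ge1$ and base point $b$. Choose
$\tilde b$ and $\tilde p$ as above. A path from $\tilde b$ to $\tilde p$, constant
if $b$ is a tangent vector, fixes a choice of $x_p$. Let $\Pi$ be the pro-$\ell$
completion of $\pi_1(X(\C),b)$ and $I_\Pi$ the augmentation ideal of
$\Zl[[\Pi]]$. Set
$$
H=H_1(\Xbar,\Zl),\qquad\Lambda=\Zl[[H]],\qquad
\A=\Lambda\otimes_{\Zl[[\Pi]]}I_\Pi.
$$
The module $\A$ is free of rank $2g$ over $\Lambda$, and $G_k$ acts on it
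semi-linearly via $\rho_b$. Define $\partial:\A\to\Lambda$ and $\mu\in\A$ by
$$
\partial\big(1\otimes(\gamma-1)\big)=[\gamma]-1,\qquad\mu=1\otimes(e^{x_p}-1).
$$

Suppose that $\chi\neq1$ is a character of $\Delta=H/\ell^nH$. Let $C\to\Xbar$ be
the corresponding covering and $D$ the inverse image of $p$. Let $B$ be the
generalized Jacobian of $C$ with modulus $D$, and $L$ the group of degree zero
combinations of the lifts of $b$. The Abel--Jacobi map defines a $1$-motive
$M=[L\to B]$ over a finite extension of $k$. (At a tangent vector one divides the
Abel--Jacobi map by $y(t)$ before evaluating, where $y$ is the cocharacter at
that point of $D$.) The realization of $M$ is the first homology of $C-D$
relative to the lifts of $b$. So, after a finite extension of $k$,
$$
\A_\chi:=\A\otimes_{\Lambda,\chi}\C=\pi_\chi V(M),\qquad
\pi_\chi:=|\Delta|^{-1}\textstyle\sum_{h\in\Delta}\chi(h)^{-1}h.
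$$
Here $\mu$ spans $W_{-2}\A_\chi$, and $\partial$ is the projection onto
$\Gr^W_0\A_\chi=\C\,\pi_\chi\tilde b$. We have
\begin{equation}
\label{eqn:period}
\delta_M(\pi_\chi\tilde b)=-\G_\chi(\tilde b)\,\mu.
\end{equation}
To see this, pair both sides with the divisor
$\sum_{h\in\Delta}\chi(h)\,h\tilde p$. It takes the value $1$ on $\mu$. The
homomorphism $B(\C)\to\C$ that it defines pulls back to a harmonic function on
$C-D$ with singularity $\chi(h)\log|t|$ at $h\tilde p$. This function is
$-\G_\chi$ plus a constant.

\subsection{Comparison of Green functions}
\label{sec:compare}

Now suppose that $X=\Xbar-\{p\}$ and $Y=\Ybar-\{q\}$ have genus $\ge1$ and base
points $b$ and $b'$. We consider equivariant isomorphisms $\alpha:U_X\to U_Y$ of
two kinds.
\begin{enumerate}
\item[(T)] The base points are tangent vectors and $\alpha$ is as in
Corollary~\ref{cor:normal}. In this case set $h=0$.
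\item[(P)] The base points are ordinary points,
$\alpha\rho_b\alpha^{-1}=\rho_{b'}$, and $\alpha(x_p)=\Ad(u)x_q$ for some
$u\in U_Y$. In this case let $h$ be the image of $u$ in $H_1(\Ybar,\Ql)$ and set
$c=0$.
\end{enumerate}
Identify $H_1(\Xbar,\Ql)$ and $H_1(\Ybar,\Ql)$ with one space $V$ by means of
$\alpha$. Choose a $\Zl$-lattice $H'\subset V$ that contains $H_X$, $H_Y$ and
$h$. Set $\Lambda'=\Zl[[H']]$. A character $\chi$ of $H'$ of finite order
restricts to characters $\chi_X\in\T_X$ and $\chi_Y\in\T_Y$.

\begin{proposition}
\label{prop:compare}
There are a non-zero $d\in\Lambda'$ and a constant $c_0\in\C$, which is zero in
case (P), with the following property. If $\chi$ has finite order and
$\chi(d)\neq0$, then $\chi_X$ and $\chi_Y$ are non-trivial and
\begin{equation}
\label{eqn:compare}
\G_{\chi_Y}(\tilde b')=\chi(h)\,\G_{\chi_X}(\tilde b)+c_0.
\end{equation}
\end{proposition}

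\begin{proof}
Conjugation by $e^{sx_q}$ acts on the Alexander module by
$m\mapsto m-s\,\partial(m)\mu$. So let $\A_Y^c$ be $\A_Y[1/\ell]$ with the twisted
action
$$
\sigma\ast m=\sigma m-c(\sigma)\,\partial(\sigma m)\,\mu.
$$

We first show that its specializations come from $1$-motives. Only case (T) needs
comment. For $v\in k^\times$, a path $\gamma_v$ from $b'$ to $vb'$ in the
punctured tangent space satisfies $\sigma\gamma_v=\gamma_v+c_v(\sigma)\mu$ in
relative homology, where $c_v$ is a Kummer cocycle of $v^{\pm1}$. Since $c$ is
unramified outside a finite set $\Sigma$, its class lies in
$\mathcal O_{k,\Sigma}^\times\otimes\Ql$. Composing $\alpha$ with
$\Ad(e^{sx_q})$ changes $c$ by an arbitrary coboundary. So we may assume that
$c=-\sum t_ic_{v_i}$, a finite sum with $t_i\in\Ql$. Let $M_Y$ be the $1$-motive
of Section~\ref{sec:special}, formed with the lifts of $b'$ and of all the
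$v_ib'$. The map
$$
m\mapsto m+\partial(m)\textstyle\sum t_i\gamma_{v_i}
$$
is an equivariant embedding of $\A^c_{Y,\chi}$ into $\pi_\chi V(M_Y)$. By
(\ref{eqn:period}), $\delta_{M_Y}$ takes the generator of $\Gr^W_0$ of its image
to
\begin{equation}
\label{eqn:twisted}
\big(c_0-\G_{\chi_Y}(\tilde b')\big)\mu,\qquad
c_0:=\textstyle\sum t_i\log|v_i|.
\end{equation}
The constant $c_0$ does not depend on $\chi$.

Next, let $\mathcal R$ be the localization of $\Lambda'$ at the kernel of
$\Lambda'\to\Zl$. It is a noetherian local domain. Its completion $\mathcal S$ is
the completed symmetric algebra of $V$. The module $\mathcal S\otimes_\Lambda\A$
equals $\mathcal S\otimes_AI$, and so depends only on the unipotent completion.
Let $N$ be the kernel of the action of $G_k$ on $V$. It acts linearly on $\A_X$
and $\A^c_Y$. The isomorphism $\alpha$ induces an $\mathcal S$-linear map
$F:\mathcal S\otimes\A_X\to\mathcal S\otimes\A^c_Y$ that satisfies
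\begin{equation}
\label{eqn:system}
\partial F=\partial,\qquad F\mu=[h]\mu,\qquad
F(\sigma m)=\sigma\ast F(m)\text{ for all }\sigma\in N.
\end{equation}
These are linear equations for the entries of $F$ with coefficients in
$\mathcal R$. As $\mathcal R$ is noetherian, finitely many of them imply the
rest. Since $\mathcal S$ is faithfully flat over $\mathcal R$, they have a
solution over $\mathcal R$. Let $d\in\Lambda'$ be a common denominator of its
entries. Multiply $d$ by $([h_1]-1)([h_2]-1)$, with non-zero $h_1\in H_X$ and
$h_2\in H_Y$, so that $\chi(d)\neq0$ implies that $\chi_X$ and $\chi_Y$ are
non-trivial.

Suppose that $\chi(d)\neq0$, and enlarge $k$ as in Section~\ref{sec:special}.
Consider the space of $N$-equivariant maps $F:\A_{X,\chi}\to\A^c_{Y,\chi}$ such
that
$$
\partial F=s\,\partial\quad\text{and}\quad F\mu=s\chi(h)\mu
$$
for some $s\in\C$. It is a $G_k$-module, and $s$ is an invariant functional on
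it. Specializing the solution of (\ref{eqn:system}) shows that this functional is
non-zero. The module is semi-simple by Lemma~\ref{lem:ss}. So it contains a
$G_k$-equivariant $F$ with $s=1$. Extend $F$ by zero to a map
$V(M_X)\to V(M_Y)$. Lemma~\ref{lem:tate}, together with (\ref{eqn:period}) and
(\ref{eqn:twisted}), now gives (\ref{eqn:compare}).
\end{proof}

\part{Reconstruction of the Curve}
\label{part:curve}

\section{The Jacobian}

We keep the notation of Section~\ref{sec:compare}.

\begin{theorem}
\label{thm:jac}
The map $H_1(\Xbar,\Ql)\to H_1(\Ybar,\Ql)$ defined by $\alpha$ is induced by an
isomorphism $a:J_X\to J_Y$ of principally polarized Jacobians.
\begin{enumerate}
\item In case (T), $R_\chi(q)-R_{a^\ast\chi}(p)$ is independent of
$\chi\in\T_Y-\{1\}$.
\item In case (P), $a(b-p)=b'-q$ in $J_Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z$ be the closure in $\T_X\times\T_Y\times S^1$ of the group of all triples
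$(\chi_X,\chi_Y,\chi(h))$, where $\chi$ is a character of $H'$ of finite order.
Points of $\ell$-power order are dense in a compact torus, so $Z$ projects onto
$\T_X$ and onto $\T_Y$.

The triples with $\chi(d)\neq0$ are dense in $Z$. To see this, suppose that they
miss a non-empty open set. Finitely many translates of this set, by triples, cover
$Z$. So there are characters $\chi_1,\dots,\chi_n$ such that
$\prod_i(\chi\chi_i)(d)=0$ for all $\chi$. The product of the twists of $d$ by the
$\chi_i$ lies in $\mathcal O[[H']]$, where $\mathcal O$ is the ring of integers of
a finite extension of $\Ql$. It is non-zero, as this ring is a domain. But it is
killed by every character of finite order, which is impossible.

By Lemma~\ref{lem:pole}, it follows that (\ref{eqn:compare}) holds at every point
of $Z$ whose first two coordinates are non-trivial. Moreover, no point of $Z$ has
exactly one of its first two coordinates trivial. Near such a point, one side of
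(\ref{eqn:compare}) would be bounded and the other would tend to infinity. So the
image of $Z$ in $\T_X\times\T_Y$ is the graph of an isomorphism of compact tori.
Denote its dual by $a:H_1(\Xbar,\Z)\to H_1(\Ybar,\Z)$. Then
$\chi(v)=\chi(av)$ for all $\chi$ and all $v\in H_1(\Xbar,\Z)$. This says that $a$
is the map induced by $\alpha$.

By Faltings' theorem, $a$ lies in $\Hom(J_X,J_Y)\otimes\Ql$. Since it is an
isomorphism of integral homology groups, it is an isomorphism of abelian
varieties. It preserves the polarizations because $\alpha(\xi_p)=\xi_q$ and
$\xi_p=-\omega$. Assertion (1) is now (\ref{eqn:compare}).

In case (P), choose $\chi_X\neq 1$ with $\G_{\chi_X}(\tilde b)\neq0$. Equation
(\ref{eqn:compare}) shows that just one point of $Z$ lies over it. So
$Z\cong\T_X\cong\T_Y$, and the third coordinate is a continuous character of
$\T_Y$. That is, $h\in H_1(\Ybar,\Z)$. Apply (\ref{eqn:compare}) to $\chi_\eta$,
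where $\eta$ is a small harmonic form on $\Ybar$. Since $a$ preserves
$\|\eta\|$, Lemma~\ref{lem:pole} gives
$$
\exp\Big(i\int_{\tilde q}^{\tilde b'}\eta\Big)
=\exp\Big(i\int_h\eta+i\int_{\tilde p}^{\tilde b}a^\ast\eta\Big)+O(\|\eta\|^2).
$$
The equality of the linear terms is assertion (2).
\end{proof}

\section{Genus Zero}

\begin{proposition}
\label{prop:genus0}
If $X$ and $Y$ have genus $0$ and rational cusps, then the bijection of
Theorem~\ref{thm:inertia} is induced by an isomorphism $\Xbar\to\Ybar$.
\end{proposition}

\begin{proof}
Place three cusps of $X$, and the corresponding cusps of $Y$, at $0,1,\infty$.
Suppose that $\lambda$ and $\lambda'$ are two further corresponding cusps. We must
show that $\lambda=\lambda'$.

Apply Corollary~\ref{cor:normal} at these cusps, and then fill in all cusps except
$0,1,\infty$. This gives a $G_k$-equivariant isomorphism between the unipotent
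fundamental groups of $\Pminus$ based at $\lambda$ and at $\lambda'$. By
Lemma~\ref{lem:weights}, it is conjugation by a unipotent path from $\lambda$ to
$\lambda'$. Since the center is trivial, this path is fixed by $G_k$.

By \cite{DG}, the torsor of such paths, modulo the third term of the lower central
series, is the realization of a torsor in the category of mixed Tate motives over
$k$. Its group is an extension of $\Q(1)^2$ by $\Q(2)$. The map
$\Ext^1(\Q,\Q(n))\to H^1(G_k,\Ql(n))$ is injective, by Kummer theory when $n=1$
and by \cite{Lev} when $n=2$. Since fixed points are unique, applying this twice
shows that the motivic torsor is trivial. So is its Hodge realization. The framed
mixed Hodge structures of the dilogarithm at $\lambda$ and $\lambda'$ are thus
isomorphic, and have the same real periods \cite{BD}:
$$
|\lambda|=|\lambda'|,\qquad|1-\lambda|=|1-\lambda'|,\qquad
\mathcal D(\lambda)=\mathcal D(\lambda').
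$$
Here $\mathcal D$ is the Bloch--Wigner function. The first two equations imply
that $\lambda'$ is $\lambda$ or $\overline\lambda$. The result follows because
$\mathcal D(\overline\lambda)=-\mathcal D(\lambda)$, and $\mathcal D$ vanishes
only on the real axis.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Number fields}

Pass to a finite extension of $k$ over which all cusps are rational. Let
$p\mapsto q$ be the bijection of Theorem~\ref{thm:inertia}. We construct an
isomorphism $f:\Xbar\to\Ybar$ over $\kbar$ that induces it. When $g=0$, this is
Proposition~\ref{prop:genus0}.

Suppose that $g\ge1$. Fill in all cusps except $p$ and $q$. By
Corollary~\ref{cor:normal} we are then in case (T). Theorem~\ref{thm:jac} gives
an isomorphism $a:J_X\to J_Y$, which does not depend on $p$. Suppose that
$p'\mapsto q'$ is a second pair of cusps. Apply Corollary~\ref{cor:normal} at $p'$
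and $q'$, and again fill in all cusps except $p$ and $q$. This kills $x_{q'}$, so
we are in case (P) with $b=p'$ and $b'=q'$. Therefore
\begin{equation}
\label{eqn:diff}
a(p'-p)=q'-q.
\end{equation}

If $g=1$, take $f$ to be the isomorphism that induces $a$ and takes one cusp $p$
to $q$. By (\ref{eqn:diff}), it matches all of the cusps.

If $g\ge2$, Torelli's theorem gives an $f$ with $f_\ast=\pm a$. When $\Ybar$ is
hyperelliptic, with involution $\iota$, we take $f_\ast=a$. Since
$R_\chi=R_\chibar$, Theorem~\ref{thm:jac} and Proposition~\ref{prop:robin} imply
that, for each cusp, either $q=f(p)$, or $\Ybar$ is hyperelliptic and
$q=\iota f(p)$. There are three cases.
\begin{enumerate}
\item If $r=1$, replace $f$ by $\iota f$ if necessary, so that $f(p)=q$.
\item If $r\ge2$ and $\Ybar$ is not hyperelliptic, then $f$ matches all of the
cusps. Also $f_\ast=a$, as otherwise (\ref{eqn:diff}) would make $2q$ and $2q'$
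linearly equivalent.
\item If $r\ge2$ and $\Ybar$ is hyperelliptic, then (\ref{eqn:diff}) says that
$f(p')+q$ and $f(p)+q'$ are linearly equivalent. If they are equal, then
$q=f(p)$. If not, they lie in the hyperelliptic pencil, so that
$q=\iota f(p')\neq\iota f(p)$. Again $q=f(p)$.
\end{enumerate}

In every case $f$ restricts to an isomorphism $X_\kbar\to Y_\kbar$. Such an
isomorphism is determined by its effect on the cusps and on $H_1(\Xbar,\Ql)$. This
proves that the map in Theorem~\ref{thm:main} is injective. It also shows that $f$
is defined over the original field $k$, because the bijection of cusps and the map
$\pm a$ both commute with $G_k$. Unless $r=1$ and $g\ge2$, the automorphism
$f_\ast^{-1}\alpha$ fixes $V$ and each $\xi_p$. It is then inner by
Lemma~\ref{lem:weights}. This proves Theorem~\ref{thm:main} for number fields.

\subsection{Finitely generated fields}
\label{sec:fg}

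Choose a smooth connected $\Q$-scheme $S$ with function field $k$ over which $X$
and $Y$ extend to families of hyperbolic curves, and over which $\Isom_S(X,Y)$ is
finite \'etale (possibly empty). The outer actions of $G_k$ factor through
$\pi_1(S)$. By Hilbert's irreducibility theorem, there is a closed point $s$ such
that $G_{k(s)}$ and $\pi_1(S)$ induce the same permutations of a geometric fiber
of $\Isom_S(X,Y)$. Specialization turns $\alpha$ into a $G_{k(s)}$-equivariant
isomorphism $U_{X_s}\to U_{Y_s}$. The isomorphism $X_s\to Y_s$ constructed above
lifts to the required isomorphism over $k$. This completes the proof of
Theorem~\ref{thm:main}. \qed

\medskip

Corollary~\ref{cor:main} follows. For finiteness when $r=1$ and $g\ge2$, note that
Lemma~\ref{lem:weights}, applied at $s$, shows that an equivariant outer
automorphism is determined by its action on $V$. This action lies in the finite
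group $\pm\Aut X$.

\section{Questions}

\begin{question}
Suppose that $X=\Xbar-\{p\}$ has genus $\ge2$, and that some equivariant
automorphism of $U_X$ acts as $-1$ on $H_1(\Xbar,\Ql)$. Must $\Xbar$ be
hyperelliptic, with $p$ a Weierstrass point?
\end{question}

An affirmative answer would remove the exception in the last assertion of
Theorem~\ref{thm:main}. The periods used here cannot decide it, as
$R_\chi=R_\chibar$.

\begin{question}
Is there an integer $n$, depending only on $g$ and $r$, such that an affine
hyperbolic curve of type $(g,r)$ is determined by the outer Galois action on the
quotient of $U_X$ of nilpotency class $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AET} A.~Alekseev, B.~Enriquez, C.~Torossian: {\em Drinfeld associators,
braid groups and explicit solutions of the Kashiwara--Vergne equations}, Publ.
Math. IH\'ES 112 (2010). Numbering as in arXiv:0903.4067.

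\bibitem{AKKN} A.~Alekseev, N.~Kawazumi, Y.~Kuno, F.~Naef: {\em The
Goldman--Turaev Lie bialgebra and the Kashiwara--Vergne problem in higher
genera}, arXiv:1804.09566.

\bibitem{And} G.~Anderson: {\em The hyperadelic gamma function}, Invent. Math. 95
(1989).

\bibitem{BD} A.~Beilinson, P.~Deligne: {\em Interpr\'etation motivique de la
conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, Proc. Sympos. Pure
Math. 55, Part 2 (1994).

\bibitem{BL} A.~Beilinson, A.~Levin: {\em The elliptic polylogarithm}, Proc.
Sympos. Pure Math. 55, Part 2 (1994).

\bibitem{BS} S.~Bergman, M.~Schiffer: {\em Kernel functions and conformal
mapping}, Compositio Math. 8 (1951).

\bibitem{Bet} L.~A.~Betts: {\em The motivic anabelian geometry of local heights on
abelian varieties}, arXiv:1706.04850.

\bibitem{BeDo} L.~A.~Betts, N.~Dogra: {\em The local theory of unipotent Kummer
maps and refined Selmer schemes}, arXiv:1909.05734.

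\bibitem{Col} R.~Coleman: {\em Anderson--Ihara theory: Gauss sums and circular
units}, Adv. Stud. Pure Math. 17 (1989).

\bibitem{Del} P.~Deligne: {\em Le groupe fondamental de la droite projective moins
trois points}, in Galois groups over $\Q$, MSRI Publ. 16 (1989).

\bibitem{DG} P.~Deligne, A.~Goncharov: {\em Groupes fondamentaux motiviques de
Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{Fal} G.~Faltings: {\em Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{Fal2} G.~Faltings: {\em Calculus on arithmetic surfaces}, Ann. of Math.
119 (1984).

\bibitem{Hai} R.~Hain: {\em The geometry of the mixed Hodge structure on the
fundamental group}, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem{Iha} Y.~Ihara: {\em Profinite braid groups, Galois representations and
complex multiplications}, Ann. of Math. 123 (1986).

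\bibitem{IKY} Y.~Ihara, M.~Kaneko, A.~Yukinari: {\em On some properties of the
universal power series for Jacobi sums}, Adv. Stud. Pure Math. 12 (1987).

\bibitem{IN} Y.~Ihara, H.~Nakamura: {\em On deformation of maximally degenerate
stable marked curves and Oda's problem}, J. Reine Angew. Math. 487 (1997).

\bibitem{Jan} U.~Jannsen: {\em Mixed motives, motivic cohomology, and
Ext-groups}, Proc. ICM Z\"urich 1994.

\bibitem{Jos} P.~Jossen: {\em On the arithmetic of $1$-motives}, thesis, Central
European University, 2009.

\bibitem{Kae} R.~Kaenders: {\em The mixed Hodge structure on the fundamental group
of a punctured Riemann surface}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem{Kim} M.~Kim: {\em The unipotent Albanese map and Selmer varieties for
curves}, Publ. RIMS 45 (2009).

\bibitem{Lev} M.~Levine: {\em The indecomposable $K_3$ of fields}, Ann. Sci.
\'Ecole Norm. Sup. 22 (1989).

\bibitem{Met} {\em Metabelian geometry of hyperbolic curves I}, preprint,
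arXiv:2612.06709.

\bibitem{Moc} S.~Mochizuki: {\em The local pro-$p$ anabelian geometry of curves},
Invent. Math. 138 (1999).

\bibitem{Nak} H.~Nakamura: {\em Galois rigidity of the \'etale fundamental groups
of punctured projective lines}, J. Reine Angew. Math. 411 (1990).

\bibitem{PS} R.~Phillips, P.~Sarnak: {\em Geodesics in homology classes}, Duke
Math. J. 55 (1987).

\bibitem{Pul} M.~Pulte: {\em The fundamental group of a Riemann surface: mixed
Hodge structures and algebraic cycles}, Duke Math. J. 57 (1988).

\bibitem{Sou} C.~Soul\'e: {\em On higher $p$-adic regulators}, Lecture Notes in
Math. 854 (1981).

\bibitem{Tam} A.~Tamagawa: {\em The Grothendieck conjecture for affine curves},
Compositio Math. 109 (1997).

\bibitem{Yam} N.~Yamaguchi: {\em The geometrically $m$-step solvable Grothendieck
conjecture for affine hyperbolic curves over finitely generated fields},
arXiv:2302.09253.

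\end{thebibliography}

\end{document}
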